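\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{a4wide}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\tA}{{\tilde A}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{\bf Log-transform and a sharp comparison principle for kinetic and
degenerate diffusions with rough coefficients}
\author{Claude}
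\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider diffusion equations in divergence form with an incompressible
transport term, such as kinetic Fokker-Planck equations. If the diffusion
matrix is changed by a factor at most $K$, we prove that the evolution
operators satisfy
$\langle g,Pf\rangle^K\le\langle g,\tilde Pf\rangle\le\langle g,Pf\rangle^{1/K}$
for all non-negative $f,g$ of unit $L^2$ norm. The exponent is optimal. The
inequality holds for every transport field, every degeneracy of the diffusion,
every domain, every time and every dimension. We deduce that Nash's estimates,
and with them the Harnack inequality, pass from a smooth equation to all its
rough perturbations, with no bracket or sector condition, and that the
fundamental solutions are bounded by powers of each other. We also obtain a gain
of integrability, a weak Harnack inequality and a rate of entropy decay for a
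kinetic equation with rough coefficients, all independent of the dimension. The
proof rests on a monotonicity formula for the Log-transform of the ratio of a
forward and a backward solution.
\end{abstract}

\section{Introduction}

The De Giorgi-Nash-Moser theory of the kinetic Fokker-Planck equation
\begin{equation}\label{e:kin}
(\partial_t+v\cdot\nabla_x)f=\nabla_v\cdot(A\nabla_vf)
\end{equation}
shows, one estimate at a time, that a rough elliptic matrix $A$ behaves like the
identity. We prove a single inequality which accounts for this fact and makes no
use of the form of the transport term.

Let $M$ be a manifold without boundary, with a smooth positive measure $\mu$.
Let $X_0,\dots,X_m$ be smooth vector fields on $M$, which may depend on time,
and assume that $\dv_\mu X_0=0$. \emph{Nothing else is required of them.} We
study
\begin{equation}\label{e:main}
(\partial_t+X_0)f=\D_Af,\qquad \D_Af:=-\sum_{i,j=1}^mX_i^*(A_{ij}X_jf),
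\end{equation}
where adjoints are taken in $L^2(\mu)$ and $A(t,x)$ is symmetric and positive
definite. The equation is posed in an arbitrary open set
$\Omega\subset\R\times M$, with absorption at the boundary. Its evolution
operator from time $s$ to time $t$ is denoted by $P^A_{s,t}$, see
Section~\ref{s:log}. We compare two matrices such that
\begin{equation}\label{e:K}
K^{-1}A\le\tA\le KA\qquad\text{for some constant }K>1 .
\end{equation}
The results are stated as a priori estimates: both matrices are smooth, but no
constant depends on their regularity. See Remark~\ref{r:meas} for measurable
matrices.

\subsection{Main results}

\begin{theorem}[Comparison principle]\label{t:main}
Assume \eqref{e:K}. For all $s<t$ and all non-negative $f,g$ with
$\|f\|_{L^2(\mu)}=\|g\|_{L^2(\mu)}=1$,
\[
\langle g,P^A_{s,t}f\rangle^{K}\ \le\ \langle g,P^\tA_{s,t}f\rangle\ \le\
\langle g,P^A_{s,t}f\rangle^{1/K}.
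\]
\end{theorem}

\begin{remark}
The exponent is optimal. Take the heat equation in a ball, $\tA=K^{\pm1}A$, and
the first Dirichlet eigenfunction for $f$ and $g$. One of the two inequalities
is then an equality.
\end{remark}

\begin{remark}
Take for $f$ and $g$ the normalized indicator functions of two sets. The first
inequality is then an expansion of positivity and the second one is an
off-diagonal upper bound. Neither requires the sets to stay away from
$\partial\Omega$, and no time is lost in the comparison.
\end{remark}

\begin{remark}
The same inequality holds for integral diffusions, see Appendix~\ref{a:jump}.
For symmetric continuous-time Markov chains on a finite set, with time-dependent
rates, it is pointwise: $p(x,y)^K\le\tilde p(x,y)\le p(x,y)^{1/K}$.
\end{remark}

We next turn to pointwise estimates. Here $\Omega=\R\times M$, and we assume that
the diffusions associated with the equations and with their adjoints do not
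explode. Let $\dist$ be a distance on $\R\times M$ which induces its topology and
whose closed balls are compact. We write $B(z,r)$ for its balls, and
$z=(s,x)$, $\zeta=(t,y)$. We assume that $|t-s|\le\dist(z,\zeta)^\beta$ for some
$\beta\ge1$. We also fix a positive function $V$ such that, for all
$z,z',\tau$ and $r,r'>0$,
\begin{equation}\label{e:V}
\mu\{y:(\tau,y)\in B(z,r)\}\le V(z,r),\qquad
\frac{V(z',r')}{V(z,r)}\le C_0\Big(1+\frac{r'+\dist(z,z')}r\Big)^Q .
\end{equation}

\begin{definition}[Nash property]\label{d:nash}
Equation~\eqref{e:main} has the \emph{Nash property} up to the scale
$r_0\in(0,\infty]$ if its transition probabilities have a density
$\Gamma_A(\zeta,z)$ and there are $C,c>0$ and $\alpha,\gamma\in(0,1]$ such that,
whenever $s<t$ and $r:=(t-s)^{1/\beta}\le r_0$,
\begin{align}
V(z,r)\,\Gamma_A(\zeta,z)&\le C\exp\big(-c(\dist(z,\zeta)/r)^\gamma\big),
\tag{U}\label{e:U}\\
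V(z,r)\,|\Gamma_A(\zeta,z)-\Gamma_A(\zeta',z')|&\le C\delta^\alpha .
\tag{H}\label{e:H}
\end{align}
In \eqref{e:H}, $0<\delta\le\frac14$, $z'\in B(z,\delta r)$,
$\zeta'\in B(\zeta,\delta r)$, and the times of $z'$ and $\zeta'$ differ by at
most $r_0^\beta$.
\end{definition}

\begin{theorem}[Stability of Nash's estimates and Harnack inequality]
\label{t:nash}
Assume \eqref{e:K}, and assume that the equation with matrix $A$ has the Nash
property up to the scale $r_0$. Set
\[
\eps=V(z,r)\,\Gamma_A(\zeta,z),\qquad r=(t-s)^{1/\beta}\le r_0 .
\]
\begin{enumerate}
\item[(i)] The equation with matrix $\tA$ has the Nash property up to the scale
$r_0$.
\item[(ii)] We have
$\ C^{-1}\eps^{L}\le V(z,r)\,\Gamma_\tA(\zeta,z)\le C\eps^{1/L}$.
\item[(iii)] Let $\eps>0$, $r\le r_0/2$ and
$R=C(1+\log_+\eps^{-1})^{1/\gamma}$. Every non-negative classical solution of
$(\partial_t+X_0)f=\D_\tA f$ in a neighborhood of $\overline{B(z,Rr)}$ satisfies
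\[
f(z)\le C\eps^{-L}f(\zeta).
\]
\end{enumerate}
The constants only depend on $K,\beta,C_0,Q$ and on the constants in the Nash
property for $A$.
\end{theorem}

\begin{remark}
For \eqref{e:kin} with $A=I$, the Nash property can be read off Kolmogorov's
formula, with $\beta=2$, $V\simeq r^{4d}$ and $r_0=\infty$. For H\"ormander
operators on a closed manifold, it follows from the hypoelliptic estimates in
the charts of \cite{nsw}. It also holds on manifolds with two-sided sub-Gaussian
bounds \cite{bbk}.
\end{remark}

\begin{remark}
No lower bound is assumed. In the presence of a drift, $\Gamma_A$ may vanish on
an open set and be far from Gaussian near its boundary \cite{cmp}. By (ii),
$\Gamma_\tA$ vanishes at exactly the same points, and at the same rate up to a
power.
\end{remark}

Since the dimension does not appear in Theorem~\ref{t:main}, it also yields
estimates that survive in systems with many particles. We illustrate this with
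\begin{equation}\label{e:ou}
(\partial_t+v\cdot\nabla_x-x\cdot\nabla_v)f=(\nabla_v-v)\cdot(A\nabla_vf),
\qquad K^{-1}I\le A(t,x,v)\le KI ,
\end{equation}
where $\mu$ is the standard Gaussian measure on $\R^{2d}$. Let $\varrho_t<1$ be
the operator norm of the $2\times2$ matrix
$\exp\big(t\big(\begin{smallmatrix}0&1\\-1&-1\end{smallmatrix}\big)\big)$.

\begin{theorem}[Dimension-free estimates]\label{t:free}
Let $t>0$ and define $\varrho\in(0,1)$ by
$\frac{1+\varrho}{1-\varrho}=K\frac{1+\varrho_t}{1-\varrho_t}$. For all $d\ge1$
and $f_0\ge0$, the solution $f_t=P^A_{0,t}f_0$ of \eqref{e:ou} satisfies
\begin{align*}
\|f_t\|_{1+1/\varrho}&\le\|f_0\|_{1+\varrho}
&&\text{(gain of integrability)},\\
\|f_0\|_{1-\varrho}&\le\|f_t\|_{1-1/\varrho}
&&\text{(weak Harnack inequality)},\\
\int f_t\log f_t\dd\mu&\le\varrho\int f_0\log f_0\dd\mu
&&\text{if }\textstyle\int f_0\dd\mu=1 .
\end{align*}
\end{theorem}

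\begin{remark}
The exponent $1-1/\varrho$ is negative. The harmonic potential is only used to
make the constants explicit. Any hypercontractive estimate for a smooth model,
for instance those of \cite{wang}, is transferred in the same way
(Proposition~\ref{p:transfer}).
\end{remark}

\begin{remark}
We only treat symmetric matrices in divergence form, with no rough first order
term. In particular, nothing is claimed about the regularity of the Landau
equation.
\end{remark}

\subsection{Historical background and motivations}

\paragraph{Kinetic equations with rough coefficients.}
For \eqref{e:kin}, local boundedness is due to A.~Pascucci and S.~Polidoro
\cite{pp}, H\"older continuity to W.~Wang and L.~Zhang \cite{wz}, and the
Harnack inequality to F.~Golse, C.~Imbert, C.~Mouhot and A.~Vasseur \cite{gimv}.
Our starting point is the proof of the weak Harnack inequality by J.~Guerand and
C.~Imbert \cite{gi}. They apply Kruzhkov's Log-transform \cite{kru} to a rough
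super-solution and compare it with a solution of the Kolmogorov equation.
Gaussian bounds are obtained in \cite{lpp,ain2}, and longer chains of
commutators are treated in \cite{adglmr}. The recent results for equations in
non-divergence form \cite{hz,lmmnsz} rely on other ideas.

\paragraph{Comparison with a smooth problem.}
The closest earlier work is that of H.~Dietert and J.~Hirsch \cite{dh}. They
derive a supremum bound and a weak Harnack inequality for a rough equation from
assumptions on the smooth one: a gain of integrability for the problem with
source terms, suitable cut-off functions, and bounds for a dual problem. They
allow lower order terms, which we do not. Theorem~\ref{t:main} needs none of
these assumptions and compares the two evolutions themselves, in both
directions. To our knowledge it is new even for uniformly parabolic equations.

\paragraph{Stability of the Harnack inequality.}
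When $X_0=0$, the parabolic Harnack inequality is stable under \eqref{e:K}. This
is a theorem of A.~Grigor'yan and L.~Saloff-Coste \cite{gri,sc} for the Gaussian
scaling, and of M.~Barlow, R.~Bass and T.~Kumagai \cite{bb,bbk} for other
scalings. The proofs go through equivalent functional inequalities. Their
non-symmetric versions \cite{lsc} require the drift to be controlled by the
Dirichlet form, which excludes $v\cdot\nabla_x$. Theorem~\ref{t:nash} has no such
restriction.

\paragraph{Large dimension.}
Space-time Poincar\'e inequalities give rates of decay in $L^2$ \cite{aamn,clw},
which can be independent of the dimension. We know of no earlier dimension-free
gain of integrability or weak Harnack inequality for a kinetic equation with
rough coefficients.

\paragraph{Forward and backward solutions.}
The product of a forward and a backward solution is the density of a
Schr\"odinger bridge. The cost of such a bridge is, up to boundary terms, the sum
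of a kinetic energy and a Fisher information \cite{cgp,glr}; see \cite{ccgr} for
the kinetic case. We were led to Theorem~\ref{t:main} by observing that each of
the two terms changes by a factor at most $K$ under \eqref{e:K}. Taking the sum
and the difference of a solution and an adjoint solution is a known device for
convection-diffusion problems \cite{fp}. The special case $X_0=0$, $\tA=KA$ of
our first inequality, with time-independent coefficients, is a continuous-time
analogue of a theorem of M.~Sa\u{g}lam \cite{sag} on powers of symmetric
matrices.

\subsection{A monotonicity formula}

Let $F$ solve \eqref{e:main} and let $G$ solve the adjoint equation, both with
matrix $A$. Let $\tilde F$ and $\tilde G$ do the same with matrix $\tA$. We prove
that
\[
t\longmapsto\int FG\,\Big(\log\frac{\tilde F}{\tilde G}-K\log\frac FG\Big)\dd\mu
\qquad\text{is non-decreasing.}
\]
In the arguments of Nash, Moser and Kruzhkov, the logarithm of a solution is
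integrated against a fixed weight, and a Poincar\'e inequality is needed to
conclude. Here the weight $FG$ moves with the equation, so that the transport
term disappears. The remaining error is absorbed by the term $K\log(F/G)$.
Jensen's inequality then gives the following stronger form of
Theorem~\ref{t:main}.

\begin{theorem}[A H\"older inequality between evolutions]\label{t:holder}
Assume \eqref{e:K} and let $\theta=1/K$. For all $s<t$, all Borel functions
$f,g\ge0$ and all non-negative $\phi,\psi\in L^2(\mu)$,
\[
\big\langle g^\theta\psi^{1-\theta},P^A_{s,t}(f^\theta\phi^{1-\theta})\big\rangle
\le\langle g,P^\tA_{s,t}f\rangle^{\theta}\,
\big(\|\phi\|_2\|\psi\|_2\big)^{1-\theta}.
\]
\end{theorem}

The choice $\phi=f$, $\psi=g$ gives the first inequality of
Theorem~\ref{t:main}. The second one follows because \eqref{e:K} is symmetric in
$A$ and $\tA$.

\paragraph{Organization of the article.}
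Theorem~\ref{t:holder} is proved in Section~\ref{s:log}. Integral estimates,
including Theorem~\ref{t:free}, are derived in Section~\ref{s:int}, and
Theorem~\ref{t:nash} in Section~\ref{s:harnack}. Appendix~\ref{a:jump} deals with
integral diffusions.

\paragraph{Notation.}
We write $Xf=(X_1f,\dots,X_mf)$, $|\xi|_A^2=A\xi\cdot\xi$ and
$\|f\|_p=(\int|f|^p\dd\mu)^{1/p}$ for $p\neq0$. Throughout, $\theta=1/K$.

\section{Evolution operators and Log-transform}\label{s:log}

\subsection{Evolution operators}

Let $Z$ be the diffusion with generator $-X_0+\D_A$, started from $\zeta=(t,y)$
and run backward in time. We set
\[
P^A_{s,t}f(y)=\E_\zeta\big[f(Z_s)\,;\ (\tau,Z_\tau)\in\Omega
\text{ for all }\tau\in[s,t]\big].
\]
Since $X_0$ is divergence free and $A$ is symmetric, the adjoint of $P^A_{s,t}$
in $L^2(\mu)$ is given by the same formula for the diffusion with generator
$X_0+\D_A$ run forward in time. In particular, $P^A_{s,t}$ is a contraction of
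every $L^p(\mu)$ with $p\ge1$.

\begin{remark}[Measurable coefficients]\label{r:meas}
Theorems~\ref{t:main} and~\ref{t:holder} are preserved under weak limits of the
operators. Consider for instance \eqref{e:kin} in $\R^{2d}$ with measurable,
bounded and uniformly elliptic matrices. Mollification preserves \eqref{e:K}. The
approximate solutions are bounded in
$L^\infty_tL^2_{x,v}\cap L^2_{t,x}H^1_v$, and they converge weakly at each time
to the unique weak solution \cite{ain1}. Both theorems thus hold for weak
solutions. In the general setting, they hold for all solutions obtained by such
an approximation.
\end{remark}

\subsection{The monotonicity formula}

In order to localize, we allow a compressible drift and a potential in this
subsection. Assume that $X_0,\dots,X_m$ vanish outside a compact subset of a
relatively compact open set $U\subset M$. Let $W\ge0$ be smooth and set
$\T=\partial_t+X_0+\frac12\dv X_0$.

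\begin{lemma}[Monotonicity]\label{l:mono}
Let $F,G,\tilde F,\tilde G$ be smooth and positive on $[s,t]\times\overline U$,
with
\begin{equation}\label{e:four}
\begin{aligned}
\T F&=\D_AF-WF,&\qquad -\T G&=\D_AG-WG,\\
\T\tilde F&=\D_\tA\tilde F-W\tilde F,& -\T\tilde G&=\D_\tA\tilde G-W\tilde G .
\end{aligned}
\end{equation}
Then $\int_UFG\dd\mu$ and $\int_U\tilde F\tilde G\dd\mu$ are constant in time,
and
\[
\mathcal M=\int_UFG\,\Big(\log\frac{\tilde F}{\tilde G}-K\log\frac FG\Big)\dd\mu
\]
is non-decreasing.
\end{lemma}

\begin{proof}
Set $h=FG$, $u=\log(F/G)$ and $\sigma=\log(FG)$, and define $\tilde u$ and
$\tilde\sigma$ in the same way. By the symmetry of $A$,
\begin{equation}\label{e:cont}
(\partial_t+X_0+\dv X_0)h=G\,\D_AF-F\,\D_AG=-\sum_{i,j}X_i^*(hA_{ij}X_ju).
\end{equation}
Hence $\int_Uh\dd\mu$ is constant, and so is $\int_U\tilde F\tilde G\dd\mu$.

We have $\D_\tA\tilde F/\tilde F=\D_\tA\log\tilde F+|X\log\tilde F|_\tA^2$, and
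likewise for $\tilde G$. In the equation for $\tilde u$, the two terms
$\frac12\dv X_0$ cancel, and we get
\begin{equation}\label{e:hj}
(\partial_t+X_0)\tilde u=\D_\tA\tilde\sigma
+\tfrac12|X\tilde u|_\tA^2+\tfrac12|X\tilde\sigma|_\tA^2-2W .
\end{equation}
Multiply \eqref{e:cont} by $\tilde u$ and \eqref{e:hj} by $h$, add, and integrate
by parts. The terms containing $X_0$ form a divergence. Since $Xh=hX\sigma$,
\begin{equation}\label{e:der}
\frac{\mathrm d}{\mathrm dt}\int_Uh\tilde u\dd\mu=\int_Uh\Big(
\tfrac12|X\tilde u|_\tA^2-AXu\cdot X\tilde u
+\tfrac12|X\tilde\sigma|_\tA^2-\tA X\sigma\cdot X\tilde\sigma-2W\Big)\dd\mu .
\end{equation}
The same identity, with $(A,F,G)$ in place of $(\tA,\tilde F,\tilde G)$, reads
\[
\frac{\mathrm d}{\mathrm dt}\int_Uhu\dd\mu
=-\int_Uh\Big(\tfrac12|Xu|_A^2+\tfrac12|X\sigma|_A^2+2W\Big)\dd\mu .
\]
The lower bound $\tA\ge A/K$ gives
\[
\tfrac12|X\tilde u|_\tA^2-AXu\cdot X\tilde u\ge-\tfrac K2|Xu|_A^2 ,
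\]
and the upper bound $\tA\le KA$ gives
\[
\tfrac12|X\tilde\sigma|_\tA^2-\tA X\sigma\cdot X\tilde\sigma
\ge-\tfrac12|X\sigma|_\tA^2\ge-\tfrac K2|X\sigma|_A^2 .
\]
Therefore $\mathcal M'\ge2(K-1)\int_UhW\dd\mu\ge0$.
\end{proof}

\subsection{Proof of the comparison principle}

\begin{proof}[Proof of Theorem~\ref{t:holder}]
\textsc{Step 1.} We first work in the setting of Lemma~\ref{l:mono}, with
$f,g,\phi,\psi$ smooth and positive on $\overline U$. Solve \eqref{e:four} with
the data
\[
F(s)=f^\theta\phi^{1-\theta},\quad G(t)=g^\theta\psi^{1-\theta},\quad
\tilde F(s)=f,\quad\tilde G(t)=g .
\]
The square roots of $A$ and $\tA$ are smooth and the vector fields have compact
support. The diffusions thus generate smooth flows \cite{kun}, and the
Feynman-Kac formula provides smooth positive solutions.

Let $N=\int_UFG\dd\mu$ and $\tilde N=\int_U\tilde F\tilde G\dd\mu$. At time $t$
we have $G^K/\tilde G=\psi^{K-1}$, so that
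\[
\log\frac{\tilde F}{\tilde G}-K\log\frac FG
=\log\frac{\tilde F\tilde G}{FG}+(K-1)\log\frac{\psi^2}{FG}.
\]
Jensen's inequality for the probability measure $FG\mu/N$ on $U$ yields
\[
\frac{\mathcal M(t)}N\le\log\frac{\tilde N}N
+(K-1)\log\frac{\|\psi\|_{L^2(U)}^2}N .
\]
At time $s$ we have $F^K/\tilde F=\phi^{K-1}$, and in the same way
\[
-\frac{\mathcal M(s)}N\le\log\frac{\tilde N}N
+(K-1)\log\frac{\|\phi\|_{L^2(U)}^2}N .
\]
We add these inequalities and use $\mathcal M(t)\ge\mathcal M(s)$. This gives
\begin{equation}\label{e:N}
N^K\le\tilde N\big(\|\phi\|_{L^2(U)}\|\psi\|_{L^2(U)}\big)^{K-1},
\end{equation}
which is the desired inequality for the evolutions \eqref{e:four}. These
evolutions are bounded in $L^2(U)$, so \eqref{e:N} extends to all bounded
non-negative Borel data.

\medskip\noindent\textsc{Step 2.} We return to the general setting. Let
$\Sigma\subset\Omega$ be compact. Choose $\eta\in C_c^\infty(M)$ equal to $1$
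near the projection of $\Sigma$ on $M$, a relatively compact open set $U$
containing the support of $\eta$, and a smooth $W\ge0$ whose zero set is
$\Sigma$. Apply Step~1 to the fields $\eta X_0,\dots,\eta X_m$ and to the
potential $kW$. The Feynman-Kac weight is
\[
\exp\Big(-\int_s^t\big(kW+\tfrac12\dv(\eta X_0)\big)(\tau,Z_\tau)\dd\tau\Big).
\]
As $k\to\infty$, it converges boundedly to the indicator function of the event
that the path stays in $\Sigma$. On this event, the truncated and the original
diffusions coincide. The theorem follows with $\Sigma$ in place of $\Omega$, for
bounded data. We conclude by monotone convergence, letting the interiors of the
sets $\Sigma$ increase to $\Omega$.
\end{proof}

\section{Integral estimates}\label{s:int}

For $p>0$, define $p_K$ by
\[
\frac1{p_K}-\frac12=\frac1K\Big(\frac1p-\frac12\Big).
\]

\begin{proposition}[Transfer of estimates]\label{p:transfer}
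Assume \eqref{e:K}, fix $s<t$ and let $p,q\in(0,\infty)$. All the inequalities
below are meant for all $f,g\ge0$.
\begin{enumerate}
\item[(a)] Let $w_0,w_1$ be positive weights. If
$\langle g,P^A_{s,t}f\rangle\le\Lambda\|w_0f\|_p\|w_1g\|_q$, then
\[
\langle g,P^\tA_{s,t}f\rangle\le\Lambda^{\theta}
\|w_0^\theta f\|_{p_K}\|w_1^\theta g\|_{q_K}.
\]
\item[(b)] If $\langle g,P^A_{s,t}f\rangle\ge\lambda\|f\|_{p_K}\|g\|_{q_K}$, then
$\langle g,P^\tA_{s,t}f\rangle\ge\lambda^K\|f\|_p\|g\|_q$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We may assume that $h=w_0^\theta f$ has norm $1$ in $L^{p_K}$. Since
$1/p_K=\theta/p+(1-\theta)/2$, we have $f=f_1^\theta\phi^{1-\theta}$ with
$f_1=h^{p_K/p}/w_0$ and $\phi=h^{p_K/2}$. Moreover
$\|w_0f_1\|_p=\|\phi\|_2=1$. Factor $g$ in the same way, and apply
Theorem~\ref{t:holder} with $A$ and $\tA$ exchanged.

(b) We may assume that $\|f\|_p=\|g\|_q=1$. Take $\phi=f^{p/2}$ and
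$\psi=g^{q/2}$. Then $f^\theta\phi^{1-\theta}=f^{p/p_K}$ has norm $1$ in
$L^{p_K}$, and similarly for $g$. Theorem~\ref{t:holder} gives
$\lambda\le\langle g,P^\tA_{s,t}f\rangle^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:free}]
Equation~\eqref{e:ou} has the form \eqref{e:main} with $X_i=\partial_{v_i}$. For
$A=I$ we have $\langle g,P^I_{0,t}f\rangle=\E[f(\xi)g(\xi')]$. Here $\xi$ and
$\xi'$ are standard and jointly Gaussian vectors of $\R^{2d}$, and their
cross-covariance has norm $\varrho_t$. This norm is less than $1$: along
$\dot x=v$, $\dot v=-x-v$, the derivative of $x^2+v^2$ is $-2v^2$, and $v$
vanishes on an interval only for the zero solution.

The inequalities of Nelson and Borell \cite{nel,bor} state that, for $f,g\ge0$,
\[
\|f\|_{1-\varrho_t}\|g\|_{1-\varrho_t}\le\E[f(\xi)g(\xi')]
\le\|f\|_{1+\varrho_t}\|g\|_{1+\varrho_t}.
\]
Since $\frac1{1\pm\varrho}-\frac12=\frac12\frac{1\mp\varrho}{1\pm\varrho}$, we
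have $(1+\varrho_t)_K=1+\varrho$ and $(1-\varrho)_K=1-\varrho_t$.
Proposition~\ref{p:transfer} therefore gives
\[
\|f\|_{1-\varrho}\|g\|_{1-\varrho}\le\langle g,P^A_{0,t}f\rangle
\le\|f\|_{1+\varrho}\|g\|_{1+\varrho}.
\]
The first two assertions follow by optimizing in $g$.

For the last one, write $\langle g,P^A_{0,t}f\rangle=\int f\otimes g\dd\pi$. The
choice $f=g=1$ shows that $\pi$ has mass $1$, so that both of its marginals equal
$\mu$. The probability measure $(f_0\otimes1)\pi$ then has marginals $f_0\mu$ and
$f_t\mu$. Let $p=1+\varrho$ and $H_\tau=\int f_\tau\log f_\tau\dd\mu$, and assume
that $H_0<\infty$. By the upper bound and Jensen's inequality,
\[
1\ge\int f_0^{1/p}\otimes f_t^{1/p}\dd\pi
\ge\exp\Big(\big(\tfrac1p-1\big)H_0+\tfrac1pH_t\Big).
\]
This means that $H_t\le\varrho H_0$.
\end{proof}

\section{The Harnack inequality}\label{s:harnack}

In this section we prove Theorem~\ref{t:nash}. The constants have the dependence
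stated there and may change from line to line. Theorem~\ref{t:holder} is used in
Lemmas~\ref{l:upper} and~\ref{l:lower}. The rest follows the classical route of
Nash, as presented in \cite{fs}.

We begin with three consequences of \eqref{e:U}. First, by \eqref{e:V}, it remains
true with $V(\zeta,r)$ in place of $V(z,r)$ after changing the constants. It is
thus invariant under time reversal. Second, summing over dyadic annuli gives
\begin{equation}\label{e:tail}
\PP_\zeta\big(\dist(\zeta,(s,Z_s))\ge R\rho\big)\le Ce^{-cR^\gamma}
\qquad\text{if }0\le t-s\le\rho^\beta,\ \rho\le r_0 .
\end{equation}
Third,
\begin{equation}\label{e:exit}
\PP_\zeta\big(\text{the path leaves }B(\zeta,R\rho)
\text{ within time }\rho^\beta\big)\le Ce^{-cR^\gamma}.
\end{equation}
Indeed, on this event the end point of the path is at distance at least $R\rho/2$
either from $\zeta$ or from the exit point. We then apply \eqref{e:tail} and the
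strong Markov property. The same bounds hold for the forward diffusion.

\subsection{The upper bound}

\begin{lemma}[Stability of the upper bound]\label{l:upper}
Assume \eqref{e:K}. If \eqref{e:U} holds for $A$, then it holds for $\tA$, with
the same $\gamma$.
\end{lemma}

\begin{proof}
Fix $\zeta_0=(t,y)$ and $r\le r_0$. Set $V_0=V(\zeta_0,r)$,
$\omega=(\dist(\cdot,\zeta_0)/r)^\gamma$ and $b=c/(2K)$, where $c$ is the
constant in \eqref{e:U}. Let
\[
p=\frac2{1+\theta},\qquad q=\frac2{1-\theta},\qquad\chi=\frac qp>1 .
\]
The exponents $p$ and $q$ are conjugate, and $\theta\sum_{j\ge0}\chi^{-j}=1/p$.

\medskip\noindent\textsc{Step 1: gain of integrability.}
Let $s'<t'$ with $t'-s'=\rho^\beta\le r^\beta$, and let
$0\le\kappa\le c(r/\rho)^\gamma$. Since $\gamma\le1$, we have
$|\omega(z)-\omega(\zeta)|\le(\dist(z,\zeta)/r)^\gamma$. By \eqref{e:V}, we also
have $V_0/V(z,\rho)\le C(r/\rho)^Qe^{b\omega(z)}$. For points $z$ and $\zeta$ at
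times $s'$ and $t'$, \eqref{e:U} thus implies
\[
\Gamma_A(\zeta,z)\le\Lambda_\rho\,e^{\kappa\omega(\zeta)}e^{-(\kappa-b)\omega(z)},
\qquad\Lambda_\rho=C(r/\rho)^QV_0^{-1}.
\]
Proposition~\ref{p:transfer}(a), with both exponents equal to $1$, gives
\begin{equation}\label{e:gain}
\|e^{-\theta\kappa\omega}P^\tA_{s',t'}f\|_q
\le\Lambda_\rho^\theta\,\|e^{-\theta(\kappa-b)\omega}f\|_p .
\end{equation}

\noindent\textsc{Step 2: iteration.}
Let $s=t-r^\beta$ and $\rho_j=c_1\chi^{-j/\gamma}r$, where $c_1<1$ is such that
$\sum_{j\ge0}\rho_j^\beta=r^\beta$. Set
\[
t_j=s+\sum_{i<j}\rho_i^\beta,\qquad
b_j=b\Big(1+\theta\sum_{i<j}\chi^{-i}\Big)\in[b,2b].
\]
Let $f\in C_c^\infty(M)$ be non-negative and let $f_j=P^\tA_{s,t_j}f$. By Jensen's
inequality, $f_{j+1}^{\chi^j}\le P^\tA_{t_j,t_{j+1}}(f_j^{\chi^j})$. Apply
\eqref{e:gain} to $f_j^{\chi^j}$ with $\kappa=K\chi^jb_{j+1}$. This is allowed
because $\kappa\le c\chi^j\le c(r/\rho_j)^\gamma$. We obtain
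\[
\|e^{-b_{j+1}\omega}f_{j+1}\|_{p\chi^{j+1}}
\le\Lambda_{\rho_j}^{\theta\chi^{-j}}\|e^{-b_j\omega}f_j\|_{p\chi^j}.
\]
The product of these constants is at most $CV_0^{-1/p}$. The solution is
continuous at $\zeta_0$ and $\omega(\zeta_0)=0$, so letting $j\to\infty$ gives
\[
P^\tA_{s,t}f(y)\le CV_0^{-1/p}\|e^{-b\omega}f\|_p .
\]
By duality, the law of $Z_s$ under $\PP_{\zeta_0}$ has a density
$\pi_{\zeta_0,s}$ with $\|e^{b\omega}\pi_{\zeta_0,s}\|_q\le CV_0^{-1/p}$.
Interpolating with $\|\pi_{\zeta_0,s}\|_1=1$, we get
\begin{equation}\label{e:L2}
\|e^{b\omega/2}\pi_{\zeta_0,s}\|_2\le CV_0^{-1/2}.
\end{equation}

\noindent\textsc{Step 3: conclusion.}
By time reversal, the forward diffusion started at $z$ has densities
$\pi^*_{z,\tau}$ which satisfy the same estimate. For $s<\tau<t$, set
\[
\Gamma_\tA(\zeta,z)=\int\pi_{\zeta,\tau}\,\pi^*_{z,\tau}\dd\mu .
\]
By duality this does not depend on $\tau$, and it is a transition density for
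both diffusions. Take $\tau=(s+t)/2$. The Cauchy-Schwarz inequality,
\eqref{e:L2} and the triangle inequality for $\dist^\gamma$ yield
\[
\Gamma_\tA(\zeta,z)\le C\big(V(\zeta,r)V(z,r)\big)^{-1/2}
e^{-c(\dist(z,\zeta)/r)^\gamma}.
\]
In view of \eqref{e:V}, this is \eqref{e:U}.
\end{proof}

\subsection{Expansion of positivity}

\begin{lemma}[Pointwise comparison]\label{l:lower}
Assume \eqref{e:K}. Assume that $\Gamma_A$ satisfies \eqref{e:U} and \eqref{e:H},
and that $\Gamma_\tA$ satisfies \eqref{e:U}. Then, for
$r=(t-s)^{1/\beta}\le r_0$,
\[
V(z,r)\Gamma_\tA(\zeta,z)\ge c\,\big(V(z,r)\Gamma_A(\zeta,z)\big)^L .
\]
\end{lemma}

\begin{proof}
Write $V=V(z,r)$ and $\eps=V\Gamma_A(\zeta,z)\le C$. We may assume that $\eps>0$.
By \eqref{e:H},
\begin{equation}\label{e:delta}
V\Gamma_A\ge\eps/2\quad\text{on }B(\zeta,\delta r)\times B(z,\delta r),
\qquad\delta=c\,\eps^{1/\alpha}\le\tfrac14,
\end{equation}
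for pairs of points whose times differ by at most $r_0^\beta$. Let
$\rho=c_2\delta r$ and
\[
f=\Gamma_\tA\big((s+\rho^\beta,\cdot),z\big),\qquad
g=\Gamma_\tA\big(\zeta,(t-\rho^\beta,\cdot)\big).
\]
These are probability densities. If $c_2$ is small, \eqref{e:tail} shows that they
have at least half of their mass in $B(z,\delta r)$ and $B(\zeta,\delta r)$
respectively. Between the times $s+\rho^\beta$ and $t-\rho^\beta$, we thus have
\[
\langle g,P^Af\rangle\ge\frac\eps{8V},\qquad
\langle g,P^\tA f\rangle=\Gamma_\tA(\zeta,z).
\]
By \eqref{e:U} for $A$, we have $(1+\dist(z,\zeta)/r)^Q\le C/\eps$. By
\eqref{e:U} for $\tA$ and \eqref{e:V}, it follows that
\[
\|f\|_2^2\,\|g\|_2^2\le\frac C{V(z,\rho)V(\zeta,\rho)}
\le\frac C{\eps\,\delta^{2Q}V^2}.
\]
Theorem~\ref{t:main} now gives
\[
\Gamma_\tA(\zeta,z)\ge\langle g,P^Af\rangle^K\big(\|f\|_2\|g\|_2\big)^{1-K}
\ge\frac cV\,\eps^K\big(\eps^{1/2}\delta^Q\big)^{K-1}.\qedhere
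\]
\end{proof}

From now on, $A$ has the Nash property and the diffusions are those of $\tA$.
They satisfy \eqref{e:tail} and \eqref{e:exit} by Lemma~\ref{l:upper}. We say that
a bounded Borel function on a closed ball has the \emph{mean value property} if
its value at each point of the open ball equals its expectation at every bounded
stopping time which is not later than the exit time. Classical solutions have
this property by It\^o's formula. So does $\Gamma_\tA(\cdot,z)$ on balls lying
strictly after the time of $z$, by the strong Markov property.

\begin{lemma}[Decrease of oscillation]\label{l:osc}
There are $\delta_0,\nu\in(0,1)$ and $R_1>1$ such that, if $\rho\le r_0/2$ and $f$
has the mean value property in $\overline{B(\zeta_0,R_1\rho)}$, then
\[
\osc_{B(\zeta_0,\delta_0\rho)}f\le(1-\nu)\osc_{\overline{B(\zeta_0,R_1\rho)}}f .
\]
\end{lemma}

\begin{proof}
Let $\zeta_0=(t,y)$, $s=t-\rho^\beta$ and $V=V(\zeta_0,\rho)$. The probability
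density $\Gamma_A(\zeta_0,(s,\cdot))$ is bounded by $C/V$. By \eqref{e:tail} and
\eqref{e:V}, it has half of its mass in a slice of $B(\zeta_0,C\rho)$, whose
measure is at most $CV$. Hence it is at least $c/V$ on a subset $E$ of this slice
with $\mu(E)\ge cV$.

Choose $\delta_0$ small. By \eqref{e:H} for $A$ and Lemma~\ref{l:lower}, we have
$\Gamma_\tA(\zeta,(s,\cdot))\ge c/V$ on $E$ for all
$\zeta\in B(\zeta_0,\delta_0\rho)$. The laws of $Z_s$ from any two such points
therefore dominate a common measure of mass $3\nu>0$. By \eqref{e:exit}, we can
choose $R_1$ so that each of the two diffusions leaves $B(\zeta_0,R_1\rho)$ before
reaching time $s$ with probability at most $\nu$. The laws of the stopped
diffusions then dominate a common measure of mass $\nu$. The mean value property
gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{t:nash}}

\begin{proof}[Proof of (i) and (ii)]
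The bound \eqref{e:U} for $\tA$ is Lemma~\ref{l:upper}. Together with the Markov
property, it gives $\Gamma_\tA(\zeta',z')\le C/V(z',r/2)$ whenever $\zeta'$ comes
at least $(r/2)^\beta$ later than $z'$. Hence $\Gamma_\tA\le C/V(z,r)$ on
$B(\zeta,r/4)\times B(z,r/4)$. Iterating Lemma~\ref{l:osc} gives the H\"older
estimate in $\zeta$. The same argument for the forward diffusion gives it in $z$.
This proves (i).

Both equations now have the Nash property. We can therefore apply
Lemma~\ref{l:lower} to the pair $(A,\tA)$ and to the pair $(\tA,A)$, which proves
(ii).
\end{proof}

\begin{proof}[Proof of (iii)]
Let $V=V(z,r)$ and let $\delta$ be as in \eqref{e:delta}. Set
\[
J=\sup_{\tau}\int_{\{x':(\tau,x')\in B(z,\delta r)\}}f(\tau,x')\dd\mu(x').
\]

\noindent\textsc{Step 1: a weak Harnack inequality.}
By \eqref{e:U}, the point $\zeta$ lies in $B(z,Rr)$ if the constant in the
definition of $R$ is large. Let $z'\in B(z,\delta r)$. By \eqref{e:delta} and
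(ii), we have $V\Gamma_\tA(\zeta,z')\ge c\eps^L$. Let $w$ be a point of
$\partial B(z,Rr)$ that comes a time $\rho^\beta$ later than $z'$, with
$0<\rho\le2r$. Then
\[
V\Gamma_\tA(w,z')\le C(r/\rho)^Qe^{-c((R-1)r/\rho)^\gamma}\le Ce^{-cR^\gamma}.
\]
By the choice of $R$, this is at most half of the previous lower bound. By the
strong Markov property, the diffusion started at $\zeta$ and killed on leaving
$B(z,Rr)$ has a density at least $c\eps^L/V$ on each slice of $B(z,\delta r)$.
Since $f\ge0$, the mean value property gives
\begin{equation}\label{e:weak}
J\le C\eps^{-L}Vf(\zeta).
\end{equation}

\noindent\textsc{Step 2: a local upper bound.}
We may assume that $f(z)>0$. Let $w$ maximize $(\delta r-\dist(w,z))^Qf(w)$ over
$\overline{B(z,\delta r)}$. For a constant $R_2\ge1$, define $\rho>0$ by
$2R_2\rho=\delta r-\dist(w,z)$. Then $f\le2^Qf(w)$ on $\overline{B(w,R_2\rho)}$,
and this ball is contained in $B(z,\delta r)$. Run the diffusion from $w$ for a
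time $\rho^\beta$, and stop it if it leaves this ball. By \eqref{e:U} and
\eqref{e:exit},
\[
f(w)\le\frac{CJ}{V(w,\rho)}+Ce^{-cR_2^\gamma}\,2^Qf(w).
\]
Fix $R_2$ so large that the last term can be absorbed. By the maximality of $w$
and \eqref{e:V},
\[
(\delta r)^Qf(z)\le(2R_2\rho)^Qf(w)\le\frac{C\rho^QJ}{V(w,\rho)}
\le\frac{Cr^QJ}V .
\]
With \eqref{e:weak}, we get $f(z)\le C\delta^{-Q}\eps^{-L}f(\zeta)$. This proves
(iii) after increasing $L$.
\end{proof}

\appendix

\section{Appendix: integral diffusions}\label{a:jump}

Let $(M,\mu)$ be a finite measure space. Let $J_t(x,\mathrm dy)$ be a measurable
family of non-negative kernels of uniformly bounded mass, such that
$\mu(\mathrm dx)J_t(x,\mathrm dy)$ is symmetric. Let $\tilde J_t=a_tJ_t$, where
$a_t(x,y)=a_t(y,x)\in[K^{-1},K]$ is measurable. Denote by $P$ and $\tilde P$ the
evolution operators of
\[
\partial_tf(x)=\int\big(f(y)-f(x)\big)J_t(x,\mathrm dy)
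\]
and of the same equation with $\tilde J$. A measure-preserving transport term can
be included, since passing to Lagrangian coordinates only changes $J_t$.

\begin{theorem}[Comparison principle for jumps]
Theorems~\ref{t:main} and~\ref{t:holder} hold for $P$ and $\tilde P$.
\end{theorem}

\begin{proof}
It suffices to prove the analogue of Lemma~\ref{l:mono} for solutions bounded above
and away from zero, since Step~1 in the proof of Theorem~\ref{t:holder} then
applies. The conservation of $\int FG\dd\mu$ follows from the symmetry of the
kernel. With the notation of that lemma, set
\[
\xi=\tfrac12\big(u(y)-u(x)\big),\qquad\eta=\tfrac12\big(\sigma(y)-\sigma(x)\big),
\]
and define $\tilde\xi$ and $\tilde\eta$ in the same way. Then
\[
\partial_th(x)=2\int\sqrt{h(x)h(y)}\,\sinh\xi\ J_t(x,\mathrm dy),\qquad
\partial_t\tilde u(x)=2\int a_t\big(e^{\tilde\eta}\cosh\tilde\xi-1\big)
J_t(x,\mathrm dy).
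\]
Let $\mathrm dn=2\sqrt{h(x)h(y)}\,\mu(\mathrm dx)J_t(x,\mathrm dy)$. Symmetrizing
in $(x,y)$, we obtain in place of \eqref{e:der}
\[
\frac{\mathrm d}{\mathrm dt}\int h\tilde u\dd\mu
=\int\Big(a_t\big(\cosh(\tilde\eta-\eta)\cosh\tilde\xi-\cosh\eta\big)
-\tilde\xi\sinh\xi\Big)\dd n .
\]
Let $\Phi=\cosh-1$. Its power series shows that
$\Phi(\tilde\xi)\ge K^2\Phi(\tilde\xi/K)$. The integrand is therefore at least
\begin{align*}
K^{-1}\Phi(\tilde\xi)-K\Phi(\eta)-\tilde\xi\sinh\xi
&\ge K\big(\Phi(\tilde\xi/K)-(\tilde\xi/K)\sinh\xi-\Phi(\eta)\big)\\
&\ge K\big(\Phi(\xi)-\xi\sinh\xi-\Phi(\eta)\big),
\end{align*}
where the last step uses the convexity of $\Phi$. By the same identity without
tildes, the integral of the last expression against $n$ is
$K\frac{\mathrm d}{\mathrm dt}\int hu\dd\mu$. Hence $\mathcal M'\ge0$.
\end{proof}

\end{document}
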